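# Cutoff for finite-range exclusion processes with open boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time to equilibrium of the exclusion process on $\{1,\dots,N\}$ with a finite-range jump kernel of drift $\gamma>0$ and general creation and annihilation rates near the two ends. Each end has a capacity, $J_\ell$ or $J_r$, which is the largest current it can sustain. We prove two results. *(i)* If $J_\ell\ne J_r$, there is cutoff in total variation at time $N\sqrt{1-4\min(J_\ell,J_r)/\gamma}\,/\,|J_r-J_\ell|$. *(ii)* If $J_\ell=J_r$, the mixing time is superlinear. For nearest-neighbour jumps, *(i)* gives cutoff for the open ASEP throughout the high and low density phases, as conjectured by Gantert, Nestoridi and Schmid. The proof uses no formula for the invariant measure.

## 1. Introduction

The asymmetric simple exclusion process (ASEP) with open boundaries is the basic model of a road that is fed at one end and drained at the other. Under hyperbolic scaling its density solves
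$$\partial_tu+\partial_xG(u)=0,\qquad G(u)=\gamma u(1-u),\tag{1.1}$$
where $\gamma$ is the drift of a particle. The stationary current may be limited by the entrance, by the exit or by the bulk. These cases are the low density, high density and maximal current phases ([Li1, DEHP]). The same picture extends to many driven systems ([PS, Ba]). See [SY] for recent results on the stationary measure of the open ASEP.

Less is known about the time needed to reach equilibrium. On a closed segment it is of order $N$ ([BBHM]), and Labbé and Lacoin [LL] proved *cutoff*: the distance to equilibrium falls from $1$ to $0$ within a time $o(N)$. With two open ends, Gantert, Nestoridi and Schmid [GNS] showed that the mixing time is of order $N$ in the high and low density phases, and conjectured cutoff. Elboim and Schmid [ES] proved this for the totally asymmetric nearest-neighbour process, through last passage percolation on a strip. That representation is not available under partial asymmetry. We know of no earlier proof of the conjecture in the partially asymmetric case, and of no cutoff theorem for these phases with longer jumps.

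We consider here any weakly irreducible finite-range kernel with $\gamma>0$, with creation and annihilation on finitely many sites at each end. The boundary rates need not be compatible with any product measure. To each end we attach a capacity, $J_\ell$ or $J_r$, in $[0,\gamma/4]$.

Our first main result (Theorem 3.1) is that, if the capacities differ, cutoff occurs at time $T^*N$, where
$$T^*=\frac{\sqrt{1-4\min(J_\ell,J_r)/\gamma}}{|J_r-J_\ell|}.\tag{1.2}$$
The microscopic rates thus enter only through three numbers. Our second main result (Theorem 3.2) is that the mixing time is superlinear if the capacities are equal. In this class of models, linear mixing therefore always comes with cutoff.

We now describe the method. The time $T^*$ is the time at which (1.1) forgets its initial datum. After that time, two coupled copies of the process have the same macroscopic profile. The difficulty is to show that they are equal at every site. With nearest-neighbour jumps, the basic coupling preserves the order of height functions, and second class particles can be compared with one another ([Re1, ACG]). These tools fail for longer jumps, because discrepancies can pass each other.

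Amir, Bahadoran, Busani and Saada [ABBS] meet the same obstacle in the hydrodynamics of multilane exclusion. Refining an argument of Bramson, Liggett and Mountford [BLM], they label the discrepancies so that each encounter with the opposite type gives a label a chance to die. A surviving label has then been crossed only a few times. This yields their macroscopic stability and quasi-interface properties. We take this idea from them (Lemma 6.1) and use it in two ways.

First, it gives the hydrodynamic behaviour near both ends, with error probabilities that are summable over geometric scales. Here we use the monotone scheme approach of [BS, Re2]. The boundary conditions are of the flux-limited type studied in [IM].

Second, we apply it to two couplings at once. Compare a configuration of macroscopic density $a$ with the equilibria of densities $a+\delta$ and $a+\delta/2$. The two families of labels travel at different speeds. A particle in excess of the first equilibrium would therefore be crossed a macroscopic number of times, and so it dies. This traps the process *exactly* between two equilibria (Proposition 5.3). For local equilibrium in the sense of weak convergence, see [BaM].

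The last ingredient is an exponential tail bound for a second class particle in equilibrium (Lemma 7.1). Its proof combines the orthogonal expansion used in [LQSY, QV] with exponential weights in the manner of [Da]. Sharper bounds are known for nearest-neighbour jumps ([LS]). Together with the trapping, this bound shows that a region where two copies agree advances at the characteristic speed.

The rest of the paper proceeds as follows. Section 2 introduces the model and the capacities. Section 3 states the results and Section 4 gives examples. Section 5 deduces cutoff from three propositions, which are proved in Sections 6, 7 and 8.

## 2. Open exclusion processes and their capacities

### 2.1. Open exclusion process

**State space.** Let $\Lambda$ be an interval of $\mathbb Z$, finite or not. Configurations are elements $\eta$ of $\{0,1\}^\Lambda$. The main case is $\Lambda=[1,N]$. When speaking of sites, we identify a real interval with its integer points.

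**Dynamics.** Fix an integer $R\ge1$ and rates $p(z)\ge0$ that vanish for $z=0$ and for $|z|>R$. Fix also rates $\alpha_i^\pm,\beta_i^\pm\ge0$ for $1\le i\le R$. The process is driven by independent Poisson *clocks* of two kinds.

- For $x,y\in\Lambda$, the *arrow* $(x,y)$ rings at rate $p(y-x)$. It moves a particle from $x$ to $y$ if $x$ is occupied and $y$ is empty.
- If $\Lambda$ has a left end, *marks* fill its $i$-th site from the left at rate $\alpha_i^+$ and empty it at rate $\alpha_i^-$. If $\Lambda$ has a right end, marks fill and empty its $i$-th site from the right at rates $\beta_i^+$ and $\beta_i^-$.

All processes use the same arrows, and intervals with a common end use the same marks there. This is the *basic coupling*. On a given interval it is attractive: $\eta_0\le\xi_0$ implies $\eta_t\le\xi_t$. On $\mathbb Z$, the Bernoulli product measure $\nu_a$ is invariant and has mean current $G(a)$ ([Li2]).

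### 2.2. Assumptions

**Assumption 2.1.**

*(i)* $\gamma:=\sum_z zp(z)>0$.

*(ii)* The integer $1$ is a sum of elements of the support of $p$.

*(iii)* $\alpha_1^+>0$ and $\beta_1^->0$.

Under *(i)*, condition *(ii)* is the weak irreducibility of [ABBS]. It allows totally asymmetric kernels.

A *path* is a sequence of distinct sites of $\Lambda$, each joined to the next by an arrow of positive rate. We always take $\Lambda$ longer than a constant depending on $p$. Then
$$\text{for all }x<y\text{ in }\Lambda\text{ there is a path from }x\text{ to }y\text{ with at most }C(y-x)\text{ steps.}\tag{2.1}$$
Indeed, to go from $x$ to $x+1$, use the steps given by *(ii)*. Take the positive ones first if $x$ is far from the right end, and the negative ones first otherwise. Then concatenate and erase loops.

By *(iii)* and (2.1), the full configuration on $[1,N]$ can be reached from any other. So there is a unique invariant measure $\pi_N$.

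**Remark 2.1.** The map $\eta\mapsto1-\eta(N+1-\cdot)$ preserves the kernel $p$ and exchanges $\alpha_i^\pm$ with $\beta_i^\mp$. We call it *the symmetry*, and we use the same name for its analogue on $\mathbb Z$.

### 2.3. Capacities

Let $u(t)$ be the expected number of particles at time $t$ for the process on $[1,\infty)$ started empty. Compare this process with a copy restarted empty at time $t$. The number of sites where they differ cannot increase, so $u(t+s)\le u(t)+u(s)$. We may therefore define
$$J_\ell:=\lim_{t\to\infty}u(t)/t.\tag{2.2}$$
Define $J_r$ in the same way from the number of holes in the process on $(-\infty,0]$ started full.

**Proposition 2.1.** *Both capacities lie in $[0,\gamma/4]$. If $b\le1/2$ and $\nu_b$ is invariant for the process on $[1,\infty)$, then $J_\ell=G(b)$.*

This is proved in Section 8. We define the effective densities $\lambda\le1/2\le\rho$ by
$$G(\lambda)=J_\ell,\qquad G(\rho)=J_r.\tag{2.3}$$

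## 3. Mixing time and cutoff

### 3.1. Definitions

For the process on $[1,N]$, set
$$d_N(t):=\max_{\eta}\big\|\mathbb P_\eta(\eta_t\in\cdot)-\pi_N\big\|_{\rm TV},\qquad t^N_{\rm mix}(\varepsilon):=\inf\{t:d_N(t)\le\varepsilon\}.$$
The *low density phase* is $J_\ell<J_r$. The *high density phase* is $J_r<J_\ell$.

### 3.2. Results

**Theorem 3.1.** *Under Assumption 2.1, suppose that $J_\ell\neq J_r$. Then for every $\varepsilon\in(0,1)$,*
$$\lim_{N\to\infty}\frac{t^N_{\rm mix}(\varepsilon)}{N}=T^*,$$
*where $T^*$ is given by (1.2).*

**Theorem 3.2.** *Under Assumption 2.1, suppose that $J_\ell=J_r$. Then $t^N_{\rm mix}(\varepsilon)/N\to\infty$ for every $\varepsilon\in(0,1/2)$.*

**Remark 3.1.** We do not determine the cutoff window in Theorem 3.1, nor the order of the mixing time in Theorem 3.2.

## 4. Examples

By attractiveness, $J_\ell$ is nondecreasing in the rates $\alpha_i^+$ and nonincreasing in the rates $\alpha_i^-$. Together with Proposition 2.1 and the symmetry, this identifies the capacities in the classical cases.

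**Example 4.1** (Open ASEP). Let $R=1$, so that $\gamma=p(1)-p(-1)$. A direct computation shows that $\nu_b$ is invariant on $[1,\infty)$ when
$$\alpha_1^+(1-b)-\alpha_1^-b=G(b).\tag{4.1}$$
If $\alpha_1^+-\alpha_1^-<\gamma/2$, then $\lambda$ is the root of (4.1) in $(0,1/2)$. Otherwise $\lambda=1/2$. The same rule with $(\beta_1^-,\beta_1^+)$ in place of $(\alpha_1^+,\alpha_1^-)$ gives $1-\rho$.

Put $\mathsf a=(1-\lambda)/\lambda$ and $\mathsf b=\rho/(1-\rho)$. The low density phase is $\mathsf a>\mathsf b$, and there
$$T^*=\frac{(\mathsf a^2-1)(\mathsf b+1)^2}{\gamma\,(\mathsf a-\mathsf b)(\mathsf a\mathsf b-1)}.$$
In the high density phase, exchange $\mathsf a$ and $\mathsf b$.

**Example 4.2** (Reservoirs). For a general kernel, reservoirs of densities $b_\ell>0$ and $b_r<1$ as in [Li1] correspond to
$$\alpha_i^+=b_\ell\sum_{y\le0}p(i-y),\qquad \alpha_i^-=(1-b_\ell)\sum_{y\le0}p(y-i),$$
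with analogous rates on the right. Then $\nu_{b_\ell}$ is invariant on $[1,\infty)$. Hence $\lambda=\min(b_\ell,1/2)$, and likewise $\rho=\max(b_r,1/2)$.

## 5. Proof of cutoff: Theorem 3.1

By the symmetry we assume $J_\ell<J_r$. Then $\lambda<1/2\le\rho<1-\lambda$. Put $v:=G'(\lambda)=\gamma(1-2\lambda)>0$. The concavity of $G$ and the bound $J_r\le\gamma/4$ give
$$T^*=\frac{1-2\lambda}{J_r-J_\ell}\ge\frac4v,\qquad J_r-J_\ell\le v(\rho-\lambda).\tag{5.1}$$

### 5.1. Preliminary material

An event holds *with high probability (w.h.p.) at scale $L$* if it fails with probability at most $CL^{-1/2}$. The constant $C$ may depend on the rates and on the parameters fixed in the statement. It does not depend on $L$, on $N$ or on initial configurations. We may thus always take $L$ large, and we omit integer parts. By the Markov property, each statement below can be applied from any deterministic time.

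A configuration is *$\kappa$-flat at density $a$* on an interval $I$ if
$$\Big|\sum_{x\in I'}(\eta(x)-a)\Big|\le\kappa|I|\quad\text{for every interval }I'\subset I.$$
When the density is not mentioned, it is $\lambda$. A $\kappa$-flat configuration on $I$ is $\kappa|I|/|I'|$-flat on any subinterval $I'$.

For $b\in\mathbb R$, let $\xi^b$ be the stationary process on $\mathbb Z$ with $\xi_0^b(x)=\mathbf 1\{U_x\le b\}$. The $U_x$ are independent uniform variables on $(0,1)$, drawn afresh at each use. The processes $\xi^b$ increase with $b$.

The first statement is the standard finite propagation property. It follows by counting chains of arrows.

**Proposition 5.1.** *There is $V\ge\gamma$ with the following property. Suppose that two processes have the same sites, marks and initial occupations in $[x,y]$, where $-\infty\le x<y\le\infty$. Then, outside probability $Ce^{-L}$, they have the same occupations and currents in $[x+VL,y-VL]$ up to time $L$.*

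The next three propositions are proved in Sections 8, 6 and 7 respectively.

**Proposition 5.2** (Hydrodynamics). *Let $K_1=2/(J_r-J_\ell)$. There exist $\kappa_0>0$ and an integer $A\ge8$ such that, for every $\kappa>0$, the process on $[1,n]$ satisfies each of the following w.h.p. at scale $n$.*

*(i) Fix $x\in(0,1]$. For any initial configuration and any given $s\ge(T^*-(1-x)/v)n$, the configuration $\eta_s$ is $\kappa$-flat on $[1,xn]$.*

*(ii) If $\eta_0$ is $\kappa_0$-flat on $[1,n]$, then $\eta_{n/(2V)}$ is $\kappa$-flat on $[1,n/A]$.*

*(iii) Fix $0<w\le1/(\gamma K_1)$ and $t\ge K_1w$. If $\eta_0$ is $\kappa$-flat on $[1,(1-w)n]$, then $\eta_{tn}$ is $3\kappa$-flat on $[1,n]$.*

*(iv) Fix $t<T^*$. If $\eta_0$ is full, then $\eta_{tn}$ has at least $[\lambda+(J_r-J_\ell)(T^*-t)-\kappa]n$ particles.*

**Proposition 5.3** (Trapping between equilibria). *Let $a\in[0,1]$ and $\delta,K>0$. There is $\kappa>0$ such that the following holds for the process on $\mathbb Z$. If $\eta_0$ is $\kappa$-flat at density $a$ on $[-(K+V)L,(K+V)L]$, then w.h.p. at scale $L$,*
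$$\xi_L^{a-\delta}\le\eta_L\le\xi_L^{a+\delta}\quad\text{on }[-KL,KL].$$

**Proposition 5.4** (Propagation of agreement). *Let $0<\varepsilon<v$. There is $\kappa>0$ such that the following holds for two processes on $\mathbb Z$. Suppose that $\eta_0$ and $\zeta_0$ are $\kappa$-flat on $[-4VL,4VL]$ and agree on $[-4VL,0]$. Then w.h.p. at scale $L$, $\eta_L=\zeta_L$ on $[-VL,(v-\varepsilon)L]$.*

We also need two lemmas. A *discrepancy* of two coupled processes is a site where they differ. For two processes on the same interval, the number of discrepancies never increases.

**Lemma 5.1.** *Consider two processes on $[1,N]$ with $k$ initial discrepancies. The expected total time during which some discrepancy lies within distance $M$ of an end is at most $C_Mk$.*

**Lemma 5.2.** *Let $\varepsilon,\kappa>0$.*

*(i) Let $n\le N$ and $s\ge(T^*-1/v+\varepsilon)N+n/v$. For the process on $[1,N]$, $\eta_s$ is $\kappa$-flat on $[1,n]$ w.h.p. at scale $n$.*

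*(ii) Let $I=[1,n]$ with $n\le2N$, or let $I$ be a subinterval of $[N/2,3N/2]$. A configuration with law $\pi_{2N}$ is $\kappa$-flat on $I$ w.h.p. at scale $|I|$.*

We prove the theorem first and the lemmas afterwards.

### 5.2. Proof of Theorem 3.1

**Lower bound.** By Proposition 5.2*(i)* with $x=1$, the density of particles under $\pi_N$ tends to $\lambda$ in probability. Comparing with part *(iv)* gives $d_N(tN)\to1$ for every $t<T^*$.

**Upper bound.** Let $\eta^0$ and $\eta^1$ be the processes on $[1,N]$ started empty and full. By attractiveness,
$$d_N(s)\le\mathbb P(\eta^0_s\ne\eta^1_s).\tag{5.2}$$
Let $\zeta$ be the stationary process on $[1,2N]$, and write $\eta$ for either of $\eta^0,\eta^1$. Fix $\varepsilon\in(0,v/2)$ and a large integer $M$. We follow the interval on which $\eta$ agrees with $\zeta$ as it grows from the left end to the right end.

*Step one: agreement near the left end.* Put $s_1=(T^*-1/v+2\varepsilon)N$ and $c_1=\min(v\varepsilon/2,1/2)$. Let $0<\delta<c_1/2$ and $L=\delta N/(2V)$.

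By Lemma 5.2, for any $\kappa>0$, both $\eta$ and $\zeta$ are w.h.p. $\kappa$-flat on $[1,c_1N]$ at time $s_1-L$. By Propositions 5.1 and 5.3, at time $s_1$ both lie between $\xi^{\lambda-\delta}$ and $\xi^{\lambda+\delta}$ on $[\delta N,c_1N/2]$. Hence they have w.h.p. at most $4\delta N$ discrepancies in $[1,c_1N/2]$.

At time $s_1$, replace $\zeta$ by the process on $[1,N]$ which equals $\zeta$ on $[1,c_1N/2]$ and $\eta$ elsewhere. W.h.p. this has no effect on $[1,M]$ during a time $c_1N/(4V)$. By Lemma 5.1, the average of $\mathbb P(\eta_s\neq\zeta_s\text{ on }[1,M])$ over that period is at most $16VC_M\delta/c_1+o(1)$.

Since $\delta$ is arbitrary, this average tends to $0$, for both choices of $\eta$. So there is a deterministic $s_2\in[s_1,s_1+\varepsilon N]$ such that
$$\mathbb P\big(\eta^0_{s_2}=\eta^1_{s_2}=\zeta_{s_2}\text{ on }[1,M]\big)\to1\quad\text{as }N\to\infty.\tag{5.3}$$

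*Step two: crossing the segment.* Propositions 5.1 and 5.4 give the following rule. Suppose that $I=[y-4VL,y+4VL]\subset(R,N-R]$, and that $\eta_s$ and $\zeta_s$ are $\kappa$-flat on $I$, with $\kappa$ as in Proposition 5.4. Then w.h.p. at scale $L$,
$$\eta_s=\zeta_s\text{ on }[1,y]\quad\Longrightarrow\quad\eta_{s+L}=\zeta_{s+L}\text{ on }[1,y+(v-\varepsilon)L].\tag{5.4}$$

Fix $\varepsilon'\in(0,v\varepsilon]$, small enough for Step three. Starting from $y=M$ at time $s_2$, apply (5.4) repeatedly with $L=\min(y,\varepsilon'N)/(8V)$, until $y\ge(1-\varepsilon')N$.

We check the flatness at each application. The current time is $s=s_2+(y-M)/(v-\varepsilon)$. With $n=y+4VL$ and $N$ large, we have
$$s\ge(T^*-1/v+\varepsilon)N+n/v.$$
Moreover $n/L$ is bounded in terms of $\varepsilon'$. So Lemma 5.2 gives the required flatness of both processes w.h.p. at scale $L$.

The values of $L$ grow geometrically from $M/(8V)$, except in a bounded number of final steps where $L$ is of order $N$. The total probability of failure is therefore at most $CM^{-1/2}$. The time used is at most $N/(v-\varepsilon)$.

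*Step three: approaching the right end.* We claim that there are constants $K_2,K_3$, independent of $\varepsilon$, such that for $w\le N/(2K_3)$ and any given $s$, w.h.p. at scale $w$,
$$\eta_s=\zeta_s\text{ on }[1,N-w]\quad\Longrightarrow\quad\eta_{s+K_2w}=\zeta_{s+K_2w}\text{ on }[1,N-w/2].\tag{5.5}$$

Put $K_0=1+VK_1$. By Proposition 5.1, at time $s+K_1w$ the two processes still agree on $[1,N-K_0w]$. From then on, apply (5.4) with $v/2$ in place of $\varepsilon$ and with $L=w/(16V)$, until $y\ge N-w/2$. This takes a fixed number of steps, and we define $K_2w$ as the total time elapsed since $s$. All the intervals $I$ used lie in $[N-(K_0+1)w,N-w/4]$.

It remains to check flatness. For $\zeta$ it follows from Lemma 5.2*(ii)*. For $\eta$, put $K_3=K_0+2+VK_2$, and consider the process on $(N-K_3w,N]$ started at time $s$ from the restriction of $\eta_s$. W.h.p. it coincides with $\eta$ on $[N-(K_0+1)w,N]$ until time $s+K_2w$. Outside its last $w$ sites, its initial configuration equals $\zeta_s$, which is flat by Lemma 5.2*(ii)*. Since $K_3\ge\gamma K_1$, Proposition 5.2*(iii)* applies at each of the times we need. This proves (5.5).

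Take $\varepsilon'\le1/(2K_3)$, and apply (5.5) with $w=\varepsilon'N,\varepsilon'N/2,\dots$ as long as $w>M$. Combining the three steps, we obtain a deterministic time
$$s_3\le\Big(T^*-\frac1v+\frac1{v-\varepsilon}+3\varepsilon+2K_2v\varepsilon\Big)N$$
such that, for $s=s_3$,
$$\mathbb P\big(\eta^0_s\neq\eta^1_s\text{ on }[1,N-M]\big)\le CM^{-1/2}+o(1).\tag{5.6}$$
The constant $C$ does not depend on $M$.

*Step four: the last discrepancies.* The left side of (5.6) is nonincreasing in $s$. Indeed, $\eta^0$ and $\eta^1$ lie between the processes restarted empty and full at any later time.

Outside the event in (5.6), at most $M$ discrepancies remain at time $s_3$. By Lemma 5.1, there is a deterministic $s\in[s_3,s_3+\varepsilon N]$ at which one of them lies in $(N-M,N]$ with probability at most $C_MM/(\varepsilon N)$. Using (5.6) again at this time $s$, together with (5.2), we get
$$\limsup_{N\to\infty}d_N(s_3+\varepsilon N)\le2CM^{-1/2}.$$
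Let $M\to\infty$ and then $\varepsilon\to0$. This gives $d_N(tN)\to0$ for every $t>T^*$. ∎

### 5.3. Proofs of Lemmas 5.1 and 5.2

*Proof of Lemma 5.1.* By the symmetry it suffices to treat the left end. Suppose that there is a discrepancy at a site $y\le M+1$, and choose a path from $1$ to $y$ by (2.1). A suitable finite sequence of creations at $1$ and of arrows along the path fills the path in both configurations.

With probability at least $c_M>0$, this sequence rings during the next unit of time and no other clock involving the path does. The number $k_s$ of discrepancies then decreases. The expected time in the statement is thus at most a constant times $\int_0^\infty\mathbb E(k_s-k_{s+1})\,ds\le k$. ∎

*Proof of Lemma 5.2.* *(i)* We may assume $\kappa\le\kappa_0$. Fix $c\in(0,1/2]$ with $c(1/v+1/V)\le\varepsilon/2$. For $n\ge cN/A$, the claim holds even with $\varepsilon/2$ in place of $\varepsilon$. This follows from Proposition 5.2*(i)*, used with flatness $\kappa c/A$ and with $x$ in a finite grid of mesh at most $v\varepsilon/2$.

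For smaller $n$, set
$$n_j=A^jn,\qquad s_j=s-\frac{n_1+\dots+n_j}{2V},$$
and let $k$ be the first index with $n_k\ge cN/A$. Then $n_k\le cN$ and $s-s_k\le cN/V$. By the first case, $\eta_{s_k}$ is w.h.p. $\kappa$-flat on $[1,n_k]$.

Suppose that $\eta_{s_j}$ is $\kappa$-flat on $[1,n_j]$. Apply Proposition 5.2*(ii)* to the process on $[1,n_j]$ started from it, and then Proposition 5.1. This shows that $\eta_{s_{j-1}}$ is $\kappa$-flat on $[1,n_{j-1}]$, outside probability $Cn_j^{-1/2}$. These errors sum to at most $Cn^{-1/2}$.

*(ii)* For $I=[1,n]$, use *(i)* and stationarity. In particular, the stationary process is w.h.p. as flat as we wish on $[1,2N]$. By Propositions 5.1 and 5.3, after a time $N/(4V)$ it lies between $\xi^{\lambda-\kappa/2}$ and $\xi^{\lambda+\kappa/2}$ on $[N/2,3N/2]$. Each of these two Bernoulli configurations is $\kappa/2$-flat on $I$ at its own density, w.h.p. at scale $|I|$. The claim follows. ∎

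## 6. Macroscopic stability and trapping: proof of Proposition 5.3

### 6.1. Preliminary definitions

A *height function* of $\eta$ satisfies $h_t(x)-h_t(x-1)=\eta_t(x)$, and $h_0(x)-h_t(x)$ is the net number of particles that have crossed the bond $(x,x+1)$ to the right by time $t$. Marks count as jumps from or to the outside, through the corresponding end. The height function is determined up to an additive constant. On $[1,N]$ it is defined for $0\le x\le N$.

Consider two processes $\eta,\xi$ on the same interval, with finitely many discrepancies, and put $\phi=h^\eta-h^\xi$. A discrepancy at $x$ is *blue* if $\eta(x)=1$ and *red* otherwise. Its *level* is $\max(\phi(x-1),\phi(x))$.

An arrow can move one discrepancy or destroy two of opposite colours. A mark can destroy one. A ring that destroys a discrepancy is called a *loss*.

We label the discrepancies by a finite-range version of the rule in [ABBS]. Fix $D\ge R$. By (2.1), there is $D'\ge D$ such that any two sites at distance at most $D$ are joined by a path of diameter at most $D'$.

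The labels of each colour are kept in increasing order from left to right. When a loss destroys a discrepancy at $z$, the labels of that colour within distance $D'$ of $z$ are called *exposed*. One of them, chosen uniformly, is deleted, and the others are reassigned in order. Thus a label moves by at most $2D'$ at a time, and only at rings involving a site within distance $D'$ of it.

**Definition 6.1.** A ring is *critical* for a label if one of the following holds.

*(a)* It involves a site within distance $D$ of the label, and just before it a discrepancy of the opposite colour is within distance $D$ of the label.

*(b)* It is a loss at which the label is exposed.

### 6.2. Crossings and macroscopic stability

**Lemma 6.1.** *The level of a label changes only at critical rings, and by at most $2D'+1$ each time. The probability that a given label has more than $m$ critical rings in its lifetime is at most $Ce^{-cm}$. The constants depend only on the rates and on $D$.*

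*Proof.* *Step one: levels.* Consider a ring that is not critical for the label.

If it moves a discrepancy of the opposite colour, that discrepancy does not pass the label, by *(a)*.

Suppose that it moves a discrepancy of the same colour, and that the label lies in the interval spanned by the arrow. By *(a)*, this interval contains no discrepancy of the opposite colour. So $\phi$ is monotone there before and after the ring, with the same values at the ends. The ordered labels therefore keep their levels.

At a loss, the label is not exposed, so it does not move. The function $\phi$ changes only between the two destroyed discrepancies, or between the destroyed discrepancy and the end of $\Lambda$. The label is not there, by *(a)* and *(b)*.

Finally, $\phi$ is $1$-Lipschitz and changes by at most $1$ at each ring. This gives the bound $2D'+1$ at critical rings.

*Step two: the number of critical rings.* Start an *attempt* whenever none is running and a discrepancy of the opposite colour is within distance $D$ of the label. Join the two sites by a path $(x_0,\dots,x_j)$ of diameter at most $D'$. Prescribe the sequence of arrows $(x_0,x_1),\dots,(x_{j-1},x_j)$, repeated $j$ times.

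This sequence sorts both configurations along the path, after which they are ordered on it. Since both colours were present on the path, the sequence produces a loss.

Let $I$ be the set of sites within distance $3D'$ of the position of the label at the start of the attempt. End the attempt at the first ring involving $I$ that is a loss or departs from the prescribed sequence. Until then the label stays in the convex hull of the path. So an attempt contains a bounded number of critical rings.

With conditional probability at least $c>0$, the rings involving $I$ follow the prescribed sequence up to its first loss. The label is then exposed, and it is deleted with probability at least $1/(2D'+1)$. A critical ring outside an attempt is of type *(b)*, and it also deletes the label with probability at least $1/(2D'+1)$. The strong Markov property now gives the exponential bound. ∎

**Corollary 6.1** (Macroscopic stability). *If there are $k$ initial discrepancies, then*
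$$\mathbb P\Big(\sup_{t,x}\phi_t(x)>\max_x\phi_0(x)+m\Big)\le Cke^{-cm}.$$

*Proof.* While discrepancies remain, $\max\phi_t$ is the level of one of them. When the last one disappears, $\phi$ changes by at most $1$, and it is constant afterwards. Apply Lemma 6.1 to each label. ∎

We will also use a local form. Suppose that two processes have the same sites and marks in $[x,y]$, that there are $O(L)$ such sites, and that $h_0^\eta\le h_0^\xi$ there. Then w.h.p. at scale $L$,
$$h_t^\eta\le h_t^\xi+\sqrt L\quad\text{on }[x+VL,y-VL],\quad t\le L.\tag{6.1}$$
To see this, replace $\xi_0$ by $\eta_0$ outside $[x,y]$, and use Proposition 5.1.

Define the plane $\Pi_a(t,x):=ax-G(a)t$.

**Lemma 6.2.** *Let $a\in[0,1]$ and $K,\kappa>0$. Let $h$ be the height function of $\xi^a$ with $h_0(0)=0$. For any given $t\le KL$, w.h.p. at scale $L$, we have $|h_t(x)-\Pi_a(t,x)|\le\kappa L$ for all $|x|\le KL$.*

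*Proof.* For $t=0$, use Kolmogorov's inequality. Next, average $h_0-h_t$ over $m=\kappa L/10$ consecutive bonds. The result is a martingale of variance at most $Ct/m$, plus the time integral of an average of local currents. By stationarity of $\nu_a$, this integral has mean $G(a)t$ and variance at most $Ct^2/m$. Conclude by Chebyshev's inequality and the Lipschitz property of $h$. ∎

### 6.3. Proof of Proposition 5.3

By the symmetry it suffices to prove the upper bound. We may assume $a+\delta<1$ and $\gamma\delta\le1$.

*Step one: two couplings.* By Proposition 5.1, we may change $\eta_0$ outside the given interval so that $|h_0^\eta(x)-ax|\le C\kappa L$ on $\mathbb Z$. For $i=1,2$, call *pair $i$* the coupling of $\eta$ with $\xi^{a+\delta/i}$, and let $\phi^i$ be its height difference.

Empty the initial configurations of these three processes outside $[-(K+1+V)L,(K+1+V)L]$. Each pair then has $O(L)$ discrepancies. Compare $\eta$ with $\xi^a$ by (6.1), and use Lemma 6.2. We find that w.h.p.
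$$\phi^i_t(x)=-\frac\delta i\,(x-\sigma_it)+O(\kappa L),\qquad\sigma_i:=\gamma\Big(1-2a-\frac\delta i\Big).\tag{6.2}$$
This holds for $t=0$ on an interval containing all the discrepancies, and for $t=L$ on $[-(K+1)L,(K+1)L]$. Note that $\sigma_2-\sigma_1=\gamma\delta/2$.

Label pair 2 with the parameter $D=R$, and let $D_2'$ be the associated constant $D'$. Label pair 1 with the parameter $D=3D_2'+R$. By Lemma 6.1, w.h.p. no label of either pair has more than $\sqrt L$ critical rings. We work on these events.

Each label keeps its level up to $O(\sqrt L)$. So (6.2) shows that a label of pair $i$ lying in $[-(K+1)L,(K+1)L]$ at time $L$ has been displaced by
$$\sigma_iL+O(\kappa L/\delta).\tag{6.3}$$

*Step two: a survivor is overtaken many times.* Suppose that $\eta_L(x)>\xi_L^{a+\delta}(x)$ for some $|x|\le KL$. Then a blue label of pair 1 is at $x$. Write $X_t$ for its trajectory.

Take $\kappa$ small in terms of $\delta$ and $K$. By (6.2), $\phi_L^2$ drops by at least $\gamma\delta^2L/16$ across $(x,x+\gamma\delta L/4]$. This interval therefore contains at least that many red labels of pair 2. By (6.3), each of them started to the left of
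$$X_0-\gamma\delta L/4+O(\kappa L/\delta)<X_0.$$
Hence each of them has passed $X$ by time $L$.

*Step three: each passage is critical for $X$.* Consider a ring at which such a label passes $X$, and suppose that it is not of type *(b)* for $X$. Then $X$ moves by at most $R$, and only if the ring involves a site within distance $R$ of it. The other label moves by at most $2D_2'$, and only if the ring involves a site within distance $D_2'$ of it. Just before the ring, both that label and the ring are therefore within distance $3D_2'+R$ of $X$.

Since $\xi^{a+\delta/2}\le\xi^{a+\delta}$, a red site of pair 2 is also a red site of pair 1. So the ring is of type *(a)* for $X$.

Only a bounded number of labels can pass $X$ at a single ring. Thus $X$ has had at least $c\delta^2L$ critical rings. For large $L$ this contradicts the bound $\sqrt L$. ∎

## 7. Characteristic speed: proof of Proposition 5.4

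Take a configuration on $\mathbb Z$, and set its value at $x$ first to $0$ and then to $1$. The two resulting processes have a single discrepancy. It is the *second class particle* started at $x$ in that configuration.

**Lemma 7.1.** *Let $X_t$ be the second class particle started at $0$ in a configuration of law $\nu_a$. For every $\varepsilon>0$ there are $C,c>0$ such that, for all $a\in(0,1)$ and $t\ge0$,*
$$\mathbb P\big(X_t\le(G'(a)-\varepsilon)t\big)\le Ce^{-ct}.$$

### 7.1. Proof of Proposition 5.4

Put $L'=\varepsilon L/(8V)$ and $I=[-3VL,3VL]$. Let $\delta>0$ be small enough that $b=\lambda+\delta<1/2$ and $G'(b)\ge v-\varepsilon/4$. Choose $\kappa$ so that Proposition 5.3 applies at scale $L'$. Then w.h.p. the following hold at time $L'$:

- both $\eta$ and $\zeta$ lie between $\xi^{\lambda-\delta}$ and $\xi^b$ on $I$;
- these two equilibria differ on at most $3\delta|I|$ sites of $I$;
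- $\eta=\zeta$ on $[-3VL,-VL']$.

By Proposition 5.1, we may replace both $\eta_{L'}$ and $\zeta_{L'}$ by $\xi^b_{L'}$ outside $I$.

For $S\subset I$, let $\xi^{[S]}$ be $\xi^b_{L'}$ with the sites of $S$ emptied. For fixed $S$, its law has density at most $2^{|S|}$ with respect to $\nu_b$. Call $(S,x)$ *slow* if the second class particle started at $x$ in $\xi^{[S]}$ has displacement at most $(v-\varepsilon/2)(L-L')$ during $[L',L]$. By Lemma 7.1, the probability that some $(S,x)$ with $x\in I$ and $|S|\le3\delta|I|$ is slow is at most
$$|I|\sum_{j\le3\delta|I|}\binom{|I|}{j}2^j\,Ce^{-cL}.$$
The constant $c$ does not depend on $\delta$. We may therefore choose $\delta$ so that this bound is exponentially small in $L$.

Now pass from $\eta_{L'}$ to $\zeta_{L'}$ by changing one discrepancy at a time. Each intermediate configuration has the form $\xi^{[S]}$ with $|S|\le3\delta|I|$. Two consecutive ones differ by a second class particle started to the right of $-VL'$. If no pair is slow, each of these particles is at time $L$ to the right of
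$$-VL'+(v-\varepsilon/2)(L-L')>(v-\varepsilon)L.$$
All the intermediate processes therefore agree on $[-VL,(v-\varepsilon)L]$ at time $L$. ∎

### 7.2. Proof of Lemma 7.1

Let $\mathcal L$ be the generator of the process on $\mathbb Z$, acting in $L^2(\nu_a)$. Local functions form a core for it ([Li2]). Put
$$\chi=a(1-a),\qquad\omega_x=\frac{\eta(x)-a}{\sqrt\chi},\qquad\omega_A=\prod_{x\in A}\omega_x.$$
The $\omega_A$, for finite $A\subset\mathbb Z$, form an orthonormal basis. For a function $f=\sum_{A\neq\emptyset}f_A\omega_A$ of mean zero and a bounded $g:\mathbb R\to\mathbb R$, set
$$M_gf:=\sum_{A\ne\emptyset}g(\min A)f_A\,\omega_A.$$

We claim the following. Let $0<\theta\le1$, and let $g$ be positive, bounded and $C^2$, with $|g'|\le\theta g$ and $|g''|\le\theta^2g$. Then
$$2\langle M_gf,\mathcal Lf\rangle\le-G'(a)\langle M_{g'}f,f\rangle+C\theta^{4/3}\langle M_gf,f\rangle,\tag{7.1}$$
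where $C$ depends only on $p$. Since $M_g$ and $M_{g'}$ are bounded, it suffices to prove this for local $f$.

*Step one: the quadratic form.* Let $s(z)=(p(z)+p(-z))/2$ and $q(z)=(p(z)-p(-z))/2$. Let $T_{xy}$ exchange the occupations of $x$ and $y$, and put $Q_{xy}=(\eta(x)-\eta(y))T_{xy}$. For local $u$ and $f$,
$$\langle u,\mathcal Lf\rangle=\sum_{x<y}\big\{s(y-x)\langle u,T_{xy}f-f\rangle+q(y-x)\langle u,Q_{xy}f\rangle\big\}.$$
We have used that $\sum_x\langle uf,\eta(x)-\eta(x+z)\rangle=0$ for each $z$. The operator $Q=Q_{xy}$ acts only on the sites $x$ and $y$, by
$$Q1=-Q(\omega_x\omega_y)=\sqrt\chi\,(\omega_x-\omega_y),$$
$$Q\omega_x=\sqrt\chi\,(\omega_x\omega_y-1)-(1-2a)\omega_y,\qquad Q\omega_y=-\sqrt\chi\,(\omega_x\omega_y-1)+(1-2a)\omega_x.$$

Write $m_A=g(\min A)$, with $m_\emptyset=f_\emptyset=0$, and write $Bx$ for $B\cup\{x\}$. Let $\sum^*$ denote the sum over $x<y\le x+R$ and over finite sets $B$ containing neither $x$ nor $y$. Inside this sum, $s$ and $q$ are evaluated at $y-x$. Since $m_{Bxy}=m_{Bx}$, we obtain
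$$\langle M_gf,\mathcal Lf\rangle=-\mathcal D+E_1+E_2+E_3+E_4,$$
where
$$\begin{aligned}
\mathcal D&=\textstyle\sum^*s\,m_{Bx}(f_{Bx}-f_{By})^2,\\
E_1&=\textstyle\sum^*s\,(m_{Bx}-m_{By})f_{By}(f_{By}-f_{Bx}),\\
E_2&=\textstyle\sqrt\chi\sum^*q\,\big[(m_{Bx}-m_B)f_{Bx}-(m_{By}-m_B)f_{By}\big]f_B,\\
E_3&=\textstyle-\sqrt\chi\sum^*q\,(m_{Bx}-m_{By})f_{Bxy}f_{By},\\
E_4&=\textstyle(1-2a)\sum^*q\,(m_{Bx}-m_{By})f_{Bx}f_{By}.
\end{aligned}$$

*Step two: the error terms.* Call $A$ *crowded* if it has at least two elements and its two smallest elements are within distance $R$. Put
$$\mathcal N=\sum_Am_Af_A^2,\qquad\mathcal K=\sum_{A\text{ crowded}}m_Af_A^2.$$
The factor $m_{Bx}-m_{By}$ vanishes unless $x<\min B$. In that case it is $O(\theta m_{Bx})$, and the two weights are comparable. A given set occurs as $Bx$, $By$ or $Bxy$ in a bounded number of such terms, and $Bxy$ is crowded. By the Cauchy–Schwarz inequality,
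$$|E_1|\le C\theta\sqrt{\mathcal N\mathcal D},\qquad|E_3|\le C\theta\sqrt{\mathcal N\mathcal K}.$$

Since $q$ is odd, it has sum zero, and
$$E_2=-\sqrt\chi\sum_B\sum_{x\notin B}(m_{Bx}-m_B)f_{Bx}f_B\sum_{y\in B}q(y-x).$$
Only the terms with $\min B-R\le x<\min B$ contribute, and for these $Bx$ is crowded. Hence $|E_2|\le C\theta\sqrt{\mathcal N\mathcal K}$.

In $E_4$, the terms with $Bx$ crowded contribute $O(\theta\sqrt{\mathcal N\mathcal K})$. In the remaining nonzero terms we have $y<\min B$, and we write
$$m_{Bx}-m_{By}=-(y-x)g'(x)+O(\theta^2g(x)),\qquad f_{Bx}f_{By}=f_{Bx}^2+f_{Bx}(f_{By}-f_{Bx}).$$
Now use $|q|\le s$, $\sum_{z>0}zq(z)=\gamma/2$ and $\mathcal K\le\mathcal N$. Altogether,
$$\langle M_gf,\mathcal Lf\rangle\le-\mathcal D-\frac{G'(a)}2\langle M_{g'}f,f\rangle+C\theta\sqrt{\mathcal N\mathcal D}+C\theta\sqrt{\mathcal N\mathcal K}+C\theta^2\mathcal N.\tag{7.2}$$

*Step three: crowded sets.* Fix $z_0>0$ with $s(z_0)>0$, and let $\ell=\lceil\theta^{-2/3}\rceil$. For a crowded set $A$, let $A_j$ be obtained by moving its smallest element a distance $jz_0$ to the left. Then
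$$f_A^2\le\frac2\ell\sum_{j=1}^\ell f_{A_j}^2+2\ell\sum_{j=1}^\ell(f_{A_j}-f_{A_{j-1}})^2.$$
Since $\theta\ell\le2$, we have $m_A\le Cm_{A_j}$. A given set equals $A_j$ for at most $R$ pairs $(A,j)$. Summing over $A$ gives
$$\mathcal K\le C\mathcal N/\ell+C\ell\,\mathcal D.$$
The last three terms of (7.2) are therefore at most
$$\mathcal D+C(\theta\ell^{-1/2}+\theta^2\ell)\mathcal N\le\mathcal D+C\theta^{4/3}\mathcal N.$$
This proves (7.1).

*Step four: conclusion.* Let $f(t)=e^{t\mathcal L}\omega_0$. By the basic coupling and translation invariance,
$$f_{\{y\}}(t)=\chi^{-1}\operatorname{Cov}(\eta_0(y),\eta_t(0))=\mathbb P(X_t=-y).$$
For $\iota>0$, the function $g(x)=(e^{-\theta x}+\iota)^{-1}$ satisfies the conditions of (7.1). So does $g_t=g(\cdot+G'(a)t)$. By (7.1) and Gronwall's inequality,
$$\langle M_{g_t}f(t),f(t)\rangle\le e^{C\theta^{4/3}t}g(0).$$
Keep only the term $A=\{y\}$, and let $\iota\to0$. This gives
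$$\mathbb P(X_t=-y)\le\exp\Big\{-\frac\theta2\big(y+G'(a)t\big)+C\theta^{4/3}t\Big\}.$$
Sum over $y\ge(\varepsilon-G'(a))t$, and choose $\theta$ with $C\theta^{1/3}\le\varepsilon/4$. ∎

## 8. Hydrodynamics: proofs of Propositions 2.1 and 5.2 and of Theorem 3.2

### 8.1. Limit profiles

Consider the process on $[1,n]$ with a deterministic initial configuration and $h_0(0)=0$. We first show that
$$\operatorname{Var}h_t(x)\le C(t+1)\log^2n.\tag{8.1}$$
Resample the clocks in one unit time interval. At the end of that interval, the height at a bond has changed by at most the number of old and new rings that can affect it. The maximum of these numbers over all bonds has second moment $O(\log^2n)$. By Corollary 6.1, the later evolution adds an error with second moment $O(\log^2n)$. The Efron–Stein inequality gives (8.1).

The functions $(t,x)\mapsto n^{-1}\mathbb Eh_{nt}(nx)$ are uniformly Lipschitz, up to rounding. A *limit profile* is a locally uniform subsequential limit $H$ of such functions on $[0,\infty)\times[0,1]$. It is Lipschitz and satisfies $0\le\partial_xH\le1$.

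By (8.1), at each fixed time the rescaled height is w.h.p. uniformly close to its mean. By compactness, it therefore suffices to prove the assertions of Proposition 5.2 for limit profiles.

Comparison with $\xi^a$, through (6.1) and Lemma 6.2, gives the following. If $[x-Vr,x+Vr]\subset(0,1)$, then
$$H(s,\cdot)\le\Pi_a(s,\cdot)+c\text{ on }[x-Vr,x+Vr]\quad\Longrightarrow\quad H(s+r,x)\le\Pi_a(s+r,x)+c.\tag{8.2}$$
The same holds with both inequalities reversed.

**Lemma 8.1.** *Every limit profile has the following properties.*

*(i) $\partial_tH+G(\partial_xH)=0$ almost everywhere.*

*(ii) For $a\in[0,1]$, the function $H-\Pi_a$ is nondecreasing in time along every segment of speed $G'(a)$.*

*(iii) The functions $H(t,0)+J_\ell t$ and $H(t,1)+J_rt$ are nondecreasing.*

*Proof.* For *(i)*, apply (8.2) and its reverse at a point of differentiability, and let $r\to0$. By *(i)* and concavity, $(\partial_t+G'(a)\partial_x)(H-\Pi_a)\ge0$ almost everywhere. This gives *(ii)*, by continuity.

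For *(iii)*, note that $H(s,\cdot)\ge H(s,0)$. Use (6.1) to compare with the process restarted empty at that time, whose initial height function is constant. By (2.2), this gives $H(s+r,0)\ge H(s,0)-J_\ell r$ for $r\le1/(2V)$. The right end follows by the symmetry, which sends $H(t,x)$ to $x+H(t,1-x)$. ∎

Let $E$ be a limit profile for the empty initial configuration. By (2.2) and Proposition 5.1,
$$E(t,0)=-J_\ell t\quad\text{for }t\le1/(2V).\tag{8.3}$$

*Proof of Proposition 2.1.* Clearly $J_\ell\ge0$. Lemma 8.1*(ii)* with $a=1/2$, together with (8.3), gives $J_\ell\le\gamma/4$. The same bounds for $J_r$ follow by the symmetry.

Suppose that $\nu_b$ is invariant on $[1,\infty)$, with $b\le1/2$. The stationary process dominates the process started empty. So $\partial_xE\le b$ near the left end at small times, and Lemma 8.1*(i)* gives $J_\ell\le G(b)$. Conversely, the marks produce at least as large a net inflow in the smaller process. Hence $G(b)t\le u(t)$, and $G(b)\le J_\ell$. ∎

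### 8.2. A comparison lemma

We first prove a boundary version of (8.2):
$$H(s,y)\le c+\lambda y\text{ for }y\in[0,Vr]\quad\Longrightarrow\quad H(s+r,0)\le c-J_\ell r+o(r).\tag{8.4}$$
Here $o(r)$ is uniform as $r\to0$. Pass to a further subsequence along which $E$ exists, and fix $T=1/(4V)$. Let $a\le\lambda$ with $a<1/2$. By Lemma 8.1*(ii)*, (8.3) and $G(a)\le J_\ell$,
$$E(T,y)\ge E(T,0)+ay\quad\text{for }y\le G'(a)T.$$
Hence $E(T,y)\ge E(T,0)+\lambda y-o(y)$, including when $\lambda=1/2$. Now use (6.1) to compare the process at time $sn$ with an independent copy that was started empty and has run for a time $Tn$. Together with (8.3), this gives (8.4). By the symmetry, the analogous statement holds at $x=1$, with slope $\rho$ and current $J_r$.

A *classical solution* is a continuous function $\Psi$ which is $C^1$ for $t>0$ and satisfies $0\le\partial_x\Psi\le1$ and $\partial_t\Psi+G(\partial_x\Psi)=0$. Planes are classical solutions. So are the *fans*
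$$\min_{a\in[a_1,a_2]}\{\Pi_a(t,x)-ay\}+\text{constant},\qquad0\le a_1\le a_2\le1.$$
Indeed, for $t>0$ the minimizer $a$ is unique, and the gradient is $(-G(a),a)$.

**Lemma 8.2.** *Let $H$ be a limit profile, let $\Psi_1=\Pi_\lambda+c$, and let $\Psi_2$ be a classical solution. Put $\Psi=\max(\Psi_1,\Psi_2)$. Assume that $H(0,\cdot)\le\Psi(0,\cdot)$ and that $\Psi_1(t,0)\ge\Psi_2(t,0)$ for $t\le T$. Assume also one of the following.*

*(a) $\Psi_2(t,1)>\Psi_1(t,1)$ for $0\le t<T$, and $\partial_x\Psi_2(t,1)=\rho$ for $0<t<T$.*

*(b) $H(t,1)\le\Psi(t,1)$ for $t\le T$.*

*Then $H\le\Psi$ on $[0,T]\times[0,1]$.*

*Proof.* By decreasing $T$ slightly and then increasing $c$ slightly, we may assume that the boundary inequalities between $\Psi_1$ and $\Psi_2$ are strict on $[0,T]$. Set
$$\Psi^\theta=\theta\log\big(e^{\Psi_1/\theta}+e^{\Psi_2/\theta}\big)\ge\Psi.$$
Its gradient is a convex combination of those of $\Psi_1$ and $\Psi_2$. By concavity, $\partial_t\Psi^\theta+G(\partial_x\Psi^\theta)\ge0$. As $\theta\to0$, its gradient tends uniformly to $(-J_\ell,\lambda)$ at $x=0$. In case *(a)*, it tends uniformly to $(-J_r,\rho)$ at $x=1$.

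Fix $\varepsilon>0$, and suppose that $H-\Psi^\theta-\varepsilon t$ has a positive maximum, attained at $(t,x)$. Then $t>0$. With derivatives taken at $(t,x)$, we have for $|y-x|\le Vr$
$$H(t-r,y)\le H(t,x)-(\partial_t\Psi^\theta+\varepsilon)r+(y-x)\partial_x\Psi^\theta+o(r).$$
If $0<x<1$, then (8.2) gives $H(t,x)\le H(t,x)-\varepsilon r+o(r)$, which is impossible. If $x=0$ and $\theta$ is small, (8.4) gives the same contradiction with $\varepsilon/2$. The point $x=1$ is excluded in the same way in case *(a)*, and by assumption in case *(b)*. Let $\theta\to0$ and then $\varepsilon\to0$. ∎

### 8.3. Proof of Proposition 5.2

Write $H_0=H(0,\cdot)$, so that $H_0(0)=0$.

*Proof of (iii).* Let $0<T\le1/\gamma$ and $0\le w\le T/K_1$. Suppose that $H_0(x)\le\lambda x+c$ on $[0,1-w]$. Apply Lemma 8.2*(a)* with $\Psi_1=\Pi_\lambda+c$ and the plane of slope $\rho$ given by
$$\Psi_2=\Psi_1+(J_r-J_\ell)(T-t)-(\rho-\lambda)(1-x).$$
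The condition at $x=0$ follows from (5.1). On $[1-w,1]$ at time $0$, we have $\Psi_2\ge\Psi_1+w\ge H_0$. We conclude that $H(T,\cdot)\le\Pi_\lambda(T,\cdot)+c$.

The same argument applies from any initial time. Taking $w=0$ and iterating, we get
$$H(s,\cdot)\le\Pi_\lambda(s,\cdot)+c\quad\Longrightarrow\quad H(t,\cdot)\le\Pi_\lambda(t,\cdot)+c\text{ for all }t\ge s.\tag{8.5}$$

Now suppose that $|H_0(x)-\lambda x|\le\kappa$ on $[0,1-w]$, and let $t\ge K_1w$. The above gives $H(t,\cdot)\le\Pi_\lambda(t,\cdot)+\kappa$. For the lower bound, follow the line of speed $v$ backwards from $(t,x)$. Since $vt\ge w$, it reaches either $[0,1-w]$ at time $0$ or the left end. Parts *(ii)* and *(iii)* of Lemma 8.1 then give $H(t,\cdot)\ge\Pi_\lambda(t,\cdot)-\kappa$. This proves *(iii)*.

*A general lower bound.* From now on, let
$$c=\max_{y\in[0,1]}\{H_0(y)-(1-\lambda)y\}\ge0,\qquad\Psi_1=\Pi_\lambda+c,$$
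and let $y^*$ be a maximizer. Follow the line of speed $G'(1-\lambda)=-v$ from $(0,y^*)$ to the left end, then the left end itself, and then a line of speed $v$. Lemma 8.1 gives
$$H(t,x)\ge\Psi_1(t,x)\quad\text{whenever }vt\ge y^*+x.\tag{8.6}$$

*Proof of (i).* Take the fan
$$\Psi_2=c+\min_{a\in[\rho,1-\lambda]}\{\Pi_a+1-\lambda-a\}.$$
At time $0$ it equals $c+(1-\lambda)x\ge H_0$. The choice $a=1-\lambda$ shows that $\Psi_2\le\Psi_1$ at $x=0$. The choice $a=\rho$ gives
$$\Psi_2-\Psi_1\le(J_r-J_\ell)(T^*-t)-(\rho-\lambda)(1-x).\tag{8.7}$$
At $x=1$ and for $t>0$, the minimizer is $\rho$, so (8.7) is an equality there. Hence Lemma 8.2*(a)* applies with $T=T^*$.

By (5.1), the right side of (8.7) is nonpositive when $t\ge T^*-(1-x)/v$. Using (8.5) after time $T^*$, we get $H\le\Psi_1$ throughout this region. Since $vT^*\ge4$, the bound (8.6) also holds there. So $H=\Psi_1$ in this region, which proves *(i)* for $s=(T^*-(1-x)/v)n$. Later times follow by the Markov property.

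*Proof of (iv).* For the full configuration, $H_0(x)=x$ and $c=\lambda$. For $t<T^*$, the bound $H\le\max(\Psi_1,\Psi_2)$ just proved gives $H(t,0)\le\lambda-J_\ell t$. Lemma 8.1*(iii)* gives $H(t,1)\ge1-J_rt$. Therefore
$$H(t,1)-H(t,0)\ge\lambda+(J_r-J_\ell)(T^*-t).$$

*Proof of (ii).* Put $T=1/(2V)$, $y_0=vT/4\le1/8$ and $\kappa_0=(1-2\lambda)y_0$. Suppose that $|H_0(x)-\lambda x|\le\kappa_0$ on $[0,1]$. Then $y^*\le y_0$. Take the fan
$$\Psi_2=c+\min_{a\in[\lambda,1-\lambda]}\{\Pi_a+(1-\lambda-a)y_0\}.$$
At time $0$ it equals $c+\min\{(1-\lambda)x,\lambda x+\kappa_0\}\ge H_0$. At $x=0$ it is at most $\Psi_1$. At $x=1$ and for $t\le T$, the minimizer is $\lambda$, because $vT\le1-y_0$. So there $\Psi_2=\Pi_\lambda+c+\kappa_0\ge H$, by (8.5). Hence Lemma 8.2*(b)* applies.

The choice $a=1/2$ gives
$$\Psi_2-\Psi_1\le(1/2-\lambda)(x+y_0-vt/2).$$
Together with (8.6), this shows that $H(T,\cdot)=\Psi_1(T,\cdot)$ on $[0,y_0]$. Any integer $A\ge1/y_0$ is suitable. ∎

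### 8.4. Proof of Theorem 3.2

Here $J_\ell=J_r$, so $\rho=1-\lambda$. Fix $T>0$, and let $H$ be a limit profile for the full configuration. Take
$$\Psi_2=1+\min_{a\in[\rho,1]}\{\Pi_a-a\},\qquad c=\max_{t\le T}\{\Psi_2(t,0)+J_\ell t\},\qquad\Psi_1=\Pi_\lambda+c.$$
Then $\Psi_2(0,x)=x=H(0,x)$. The choice $a=\rho$ shows that $c\le\lambda$. If $\lambda=1/2$, a choice of $a$ slightly above $1/2$ shows that this inequality is strict. In all cases $c<1/2$.

At $x=1$ we have $\Psi_2-\Psi_1=1-\lambda-c>0$. By Lemma 8.2*(a)* and Lemma 8.1*(iii)*,
$$H(T,1)-H(T,0)\ge(1-J_rT)-(c-J_\ell T)=1-c>1/2.$$
So, with probability tending to $1$, the process started full has more than $N/2$ particles at time $TN$. By the symmetry, the process started empty has fewer than $N/2$. The total variation distance between their laws tends to $1$, and hence $\liminf_Nd_N(TN)\ge1/2$. Since $T$ is arbitrary, the theorem follows. ∎
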